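\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,paralist}
\usepackage[round]{natbib}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\gM}{\mathsf{M}}
\newcommand{\gE}{\mathsf{E}}
\newcommand{\gX}{\mathsf{X}}
\newcommand{\gF}{\mathsf{F}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The Worst-Case Number of Sweeps of the\\ Cyclic Jacobi Method Is Exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many sweeps the row-cyclic Jacobi eigenvalue method needs to halve the off-diagonal norm of a symmetric $n\times n$ matrix.
The method has been known to converge since 1960, and a few sweeps usually suffice, but the available guarantee is $2^{\Oc(n^2)}$ sweeps.
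We prove that the worst case in exact arithmetic is $2^{\Theta(n)}$.
For the lower bound, we show that the method can be made to repeat any prescribed sweep on $m$ indices, as accurately and for as long as desired, inside a matrix of order $34m$.
We also prove that $\Oc(\sqrt n)$ sweeps suffice in expectation when the pivots are reshuffled before each sweep.
The proof of this last bound carries the epoch-wise analysis of shuffling-type gradient methods over to plane rotations.
\end{abstract}

\section{Introduction}
Let $A\in\R^{n\times n}$ be symmetric, and let $S(A):=(\sum_{p<q}a_{pq}^2)^{1/2}$ be its off-diagonal norm.
Diagonalizing $A$ amounts to the finite-sum problem
\begin{equation}\label{P}
\min_{VV^\top=I}\Big\{S(VAV^\top)^2=\sum_{p<q}(VAV^\top)_{pq}^2\Big\}.\tag{P}
\end{equation}
Jacobi's method picks one term of \eqref{P}, the \emph{pivot}, and annihilates it by a plane rotation.
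A pass over all $N:=n(n-1)/2$ terms is a \emph{sweep}.
The textbook version is \emph{row-cyclic}: each sweep visits the pairs $(p,q)$ in lexicographic order.
We ask for the growth of
\[
\tau(n):=\min\{T:\ T\text{ row-cyclic sweeps at least halve }S(A)\text{ for every symmetric }A\in\R^{n\times n}\}.
\]

\paragraph{Motivation.} Three considerations lead to this question.

$\bullet$ First, theory and experience are far apart.
The estimate of \citet{HZ} gives $\tau(n)\le 2^{\Oc(n^2)}$, whereas \citet{BL} argue heuristically that $\Oc(\log n)$ sweeps are typical.
The lack of a rigorous theory for the number of sweeps is noted by \citet[Section~8.5]{GVL} and, recently, by \citet{DS}.
As far as we know, even $\tau(n)=\Oc(\log n)$ had not been excluded.

$\bullet$ Second, one slow sweep does not answer the question.
The matrix determines the rotation angles.
It has about $n^2/2$ free entries, while $T$ sweeps use about $Tn^2/2$ angles.
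One might therefore hope that unfavorable angles cannot persist.

$\bullet$ Third, a sweep is an epoch of a shuffling-type method.
\citet{NTPNV} analyze such methods by comparing a whole epoch with quantities frozen at its start.
They bound the drift of the inner iterates in terms of the quantity that measures progress, up to a term that contributes only at third order in the stepsize.
Jacobi's method has no stepsize, and its rotations can be large even when its progress is tiny.
Nevertheless, both parts of their idea have counterparts here.
Bounding drift by progress gives our bound for randomized reshuffling.
Freezing a pass, with a ratio of vector lengths in place of the stepsize, resembles one step of our lower bound (Lemma~\ref{le:freeze}).

\paragraph{Contribution.} Our results are the following.
\begin{compactitem}
\item[(a)] Every row-cyclic sweep multiplies $S^2$ by at most $1-6^{-n}$ (Theorem~\ref{th:upper}).
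\item[(b)] Any table of angles in $(-\pi/4,\pi/4)$ can be repeated for arbitrarily many sweeps, to arbitrary accuracy, at a constant-factor cost in dimension (Theorem~\ref{th:repeat}).
\item[(c)] Some matrices need $2^{\Omega(n)}$ sweeps to halve $S$ (Theorem~\ref{th:lower}). Hence $\tau(n)=2^{\Theta(n)}$.
\item[(d)] With randomized reshuffling, a sweep multiplies $\E[S^2]$ by at most $1-1/(26\sqrt n)$ (Theorem~\ref{th:rr}).
\end{compactitem}

\paragraph{Comparison.}
The contraction factors of \citet{HZ} and \citet{HB} have the form $1-2^{-\Theta(n^2)}$.
Part (a) lowers the exponent to $\Oc(n)$.
Part (c) shows that this order is optimal, even for analyses that combine many sweeps.
The closest negative result we know is that of \citet{BH}, who show that a single sweep can be arbitrarily ineffective under certain other orderings.
Our bound concerns the standard ordering and exponentially many consecutive sweeps.
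Like these works, we measure progress relative to $S(A)$; Remark~\ref{rem:scope} explains what this leaves open.

\paragraph{Related work.}
\citet{FH} proved that the row-cyclic method converges.
Equivalences between orderings go back to \citet{Ha} and \citet{SS}.
\citet{BP} report a failure of a cyclic Jacobi method caused by rounding.
Asymptotic quadratic convergence holds for distinct eigenvalues \citep{Wi}.
It also holds for multiple eigenvalues when the corresponding diagonal entries are adjacent \citep{Hari}.
Our examples interleave two tight clusters, so there is no conflict with these results.

Greedy pivoting multiplies $S^2$ by at most $1-1/N$ per step, and independent uniform pivoting does so in expectation \citep{DS}.
Both therefore halve $S$ within $\Oc(N)$ steps.
For coordinate descent on quadratics, the gap between cyclic and independent selection is polynomial \citep{SY}.
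For Jacobi's method it turns out to be exponential.

\paragraph{Paper outline.}
Section~\ref{sec:alg} gives the algorithm and two lemmas.
Sections~\ref{sec:cyc} and~\ref{sec:rr} treat the row-cyclic and reshuffled orders.
The appendices contain all proofs, which do not depend on the cited results.

\section{The Shuffling-Type Jacobi Algorithm and Technical Lemmas}\label{sec:alg}

\subsection{The generic algorithm}
For $p<q$, $c=\cos\theta$, and $s=\sin\theta$, let $R_{pq}(\theta)$ replace $(x_p,x_q)$ by $(cx_p+sx_q,\,-sx_p+cx_q)$ and fix the other coordinates.
A \emph{Jacobi step} at $(p,q)$ replaces $A$ by $R_{pq}(\theta)AR_{pq}(\theta)^\top$, where
\begin{equation}\label{eq:angle}
(a_{pp}-a_{qq})\sin2\theta=2a_{pq}\cos2\theta,\qquad |\theta|\le\pi/4 .
\end{equation}
The step sets $a_{pq}$ to zero, changes $a_{pp}$ and $a_{qq}$ by $\pm a_{pq}\tan\theta$, and rotates each pair $(a_{pr},a_{qr})$ with $r\ne p,q$.
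It therefore lowers $S^2$ by exactly $a_{pq}^2$.

\begin{algorithm}[ht]
\caption{(Shuffling-Type Jacobi Algorithm for \eqref{P})}\label{alg}
\begin{algorithmic}[1]
\STATE Set $\tilde A_0:=A$.
\FOR{$t=1,\dots,T$}
\STATE Choose an ordering of the $N$ pairs $p<q$.
\STATE Starting from $\tilde A_{t-1}$, take a Jacobi step at each pair in turn. Call the result $\tilde A_t$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

The row-cyclic method always uses the lexicographic ordering.
\emph{Randomized reshuffling} draws an independent uniform ordering for each sweep.

\subsection{Model assumptions}
We assume $n\ge2$ and exact arithmetic.
A step is \emph{regular} if $a_{pp}\ne a_{qq}$ before it, and a run is regular if all its steps are.
At a regular step, \eqref{eq:angle} has a unique solution, which is a smooth function of the matrix.
Thus a finite regular run stays regular under small perturbations and depends smoothly on them.
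Our upper bounds allow any solution of \eqref{eq:angle}.
Our lower bound uses only regular runs, so it does not depend on how ties are broken.

The angles are unchanged if $A$ is multiplied by a positive number or shifted by a multiple of $I$.
If $A$ is the Gram matrix of vectors $z_1,\dots,z_n$, a step replaces $(z_p,z_q)$ by $(cz_p+sz_q,\,-sz_p+cz_q)$.
We then speak of running the method on these vectors.
For $z\ne0$, we write $P_z:=I-zz^\top/\|z\|^2$.

\subsection{Technical lemmas for the analysis}
The first lemma is a standard reordering fact \citep{Ha,SS}.

\begin{lem}\label{le:order}
A row-cyclic sweep can be turned into either of the following orderings by swapping adjacent disjoint pairs. This changes neither the pivot values, nor the angles, nor the final matrix.
\begin{compactitem}
\item[(a)] \emph{Waves.} For $r=3,\dots,2n-1$, take all pairs with $p+q=r$.
\item[(b)] \emph{Phases.} Split the indices into consecutive groups. For $i\le j$ in lexicographic order, phase $(i,j)$ takes the pairs with $p$ in group $i$ and $q$ in group $j$, in lexicographic order.
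\end{compactitem}
\end{lem}

The second lemma freezes long vectors while they pass over short ones.
That a rotation of very unequal vectors is almost a Gram--Schmidt step is well known \citep{Dr}.
Give each vector $z_i$ an integer \emph{level} $\ell_i\ge0$.
A \emph{reduced step} at $(p,q)$ is a Jacobi step if $\ell_p=\ell_q$.
Otherwise it keeps the vector $z$ of smaller level and applies $P_z$ to the other vector.

\begin{lem}\label{le:freeze}
Consider finitely many reduced steps from $(z_i)$. Suppose that every step between equal levels is regular and that every projection $P_z$ has $z\neq0$.
Then, for small $\delta>0$, the Jacobi steps at the same pairs from $(\delta^{\ell_i}z_i)$ are regular.
After each step, the $i$th vector is $\delta^{\ell_i}(z_i'+\Oc(\delta^2))$, where $z_i'$ is its reduced counterpart.
Angles between equal levels differ from the reduced angles by $\Oc(\delta^2)$, and all other angles are $\Oc(\delta)$.
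\end{lem}

\section{Convergence Analysis for the Row-Cyclic Case}\label{sec:cyc}

\subsection{The upper bound}
We begin with a contraction estimate, proved in Appendix~\ref{ap:upper}.

\begin{thm}\label{th:upper}
For the row-cyclic ordering and every symmetric $A\in\R^{n\times n}$,
\[
S(\tilde A_t)^2\le(1-6^{-n})\,S(\tilde A_{t-1})^2\qquad(t\ge1).
\]
\end{thm}

\subsection{The lower bound}
An \emph{angle table} of order $m$ is a family $(\theta_{pq})_{1\le p<q\le m}$ with all $|\theta_{pq}|<\pi/4$.
In the next result, proved in Appendix~\ref{ap:repeat}, the dimension does not depend on $T$.

\begin{thm}\label{th:repeat}
Fix an angle table of order $m$, an integer $T\ge1$, and $\varepsilon>0$.
Let $\gX:=\{24m+1,\dots,25m\}$, identified in order with $\{1,\dots,m\}$.
There is a symmetric matrix $H$ of order $34m$ whose first $T$ row-cyclic sweeps are regular and each satisfy the following.
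The angle at every pair $(p,q)$ inside $\gX$ is within $\varepsilon$ of $\theta_{pq}$, and every other angle is within $\varepsilon$ of zero.
\end{thm}

In Appendix~\ref{ap:lower} we apply this to a table that keeps moving off-diagonal mass away from the approaching pivots.

\begin{thm}\label{th:lower}
Let $k:=\lfloor n/204\rfloor\ge1$ and $T\ge1$.
There is a non-diagonal symmetric $A\in\R^{n\times n}$, with spectrum in $[1/2,5/2]$, whose first $T$ row-cyclic sweeps are regular and satisfy
\[
S(\tilde A_T)\ \ge\ \big(1-5T(3/4)^k\big)\,S(A).
\]
\end{thm}

The factor in Theorem~\ref{th:lower} exceeds $1/2$ when $T<(4/3)^k/10$.
Also, $(1-6^{-n})^{2\cdot6^n}\le e^{-2}<1/4$.
This gives our main conclusion.

\begin{cor}\label{cor}
For every $n\ge2$,
\[
\tfrac1{10}\,(4/3)^{\lfloor n/204\rfloor}\ \le\ \tau(n)\ \le\ 2\cdot6^n .
\]
\end{cor}

\begin{rem}[Scope]\label{rem:scope}
Corollary~\ref{cor} also holds for the column-cyclic ordering, which gives the same $\tilde A_t$ by the proof of Lemma~\ref{le:order}.
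The matrices in Theorem~\ref{th:lower} are well conditioned, but $S(A)/\|A\|_F$ is extremely small and their entries require very high precision.
The theorem rules out every guarantee $S(\tilde A_T)\le S(A)/2$ with $T=2^{o(n)}$.
It gives no lower bound for the stopping rule $S(\tilde A_T)\le\varepsilon\|A\|_F$ with fixed $\varepsilon$, for floating-point arithmetic, or for random inputs.
\end{rem}

\section{Convergence Analysis for the Reshuffled Case}\label{sec:rr}
Reshuffling still visits every pivot once per sweep, but it removes the exponential worst case.
The proof is in Appendix~\ref{ap:rr}.

\begin{thm}\label{th:rr}
For randomized reshuffling and every symmetric $A\in\R^{n\times n}$,
\[
\E\big[S(\tilde A_T)^2\big]\le\Big(1-\frac1{26\sqrt n}\Big)^T S(A)^2 .
\]
\end{thm}

We do not claim that the order $\sqrt n$ is optimal.

\section{Conclusions}
In the worst case, the row-cyclic Jacobi method needs $2^{\Theta(n)}$ sweeps to halve the off-diagonal norm.
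Randomized reshuffling needs only $\Oc(\sqrt n)$ in expectation.
We leave open the base of the exponential and the exact rate under reshuffling.
We also leave open whether the row-cyclic method always reaches $S\le\varepsilon\|A\|_F$ in a number of sweeps polynomial in $n$ and $\log(1/\varepsilon)$.

\appendix
\section{Key Technical Lemmas}

\subsection{The outline of the lower bound}
The construction has four steps.
\begin{compactitem}
\item We find $m$ vectors on which one sweep has the prescribed angles (Lemma~\ref{le:one}).
\item A fixed product of projections returns these vectors to their starting position, up to scale (Lemma~\ref{le:proj}). By Lemma~\ref{le:freeze}, longer vectors can supply the projections.
\item The method would normally orthogonalize those longer vectors. To prevent this, we give them large orthogonal components. Still longer vectors (Lemma~\ref{le:shrink}) rescale the components so that they dominate only when the projecting vectors meet each other.
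\item We interleave two copies of the resulting matrix, with widely separated diagonals. The block between them is rotated by both copies but barely affects either. It carries almost all of $S$.
\end{compactitem}

\subsection{General lemmas}
\begin{proof}[The proof of Lemma~\ref{le:order}]
Steps at disjoint pairs do not change each other's $2\times2$ pivot blocks, and their rotations commute.
Two such steps can therefore be swapped when they are adjacent.
In the row-cyclic ordering, and in (a) and (b), every index meets its partners in increasing order.
So any two pairs that share an index have the same relative order in all three orderings.
Sorting one ordering into another by adjacent transpositions thus swaps only disjoint pairs.
\end{proof}

\begin{proof}[The proof of Lemma~\ref{le:freeze}]
We use induction over the steps.
For equal levels, the claim follows from scale invariance and the smoothness of a regular step.
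For unequal levels, a common rescaling turns the two vectors into $z$ and $\lambda y$.
Here $0<\lambda\le\delta$, both $y$ and $z$ are bounded, and $\|z\|$ is bounded away from zero.
The step is regular for small $\delta$.
If $z$ comes first, \eqref{eq:angle} gives $\theta=\lambda\ip{z,y}/\|z\|^2+\Oc(\lambda^3)$, and hence
\[
cz+s\lambda y=z+\Oc(\lambda^2),\qquad -sz+c\lambda y=\lambda P_zy+\Oc(\lambda^3).
\]
If $z$ comes second, $\theta$ changes sign and the same two vectors result.
Since $P_zy$ is smooth in $(z,y)$ for $z\ne0$, the induction continues.
\end{proof}

\subsection{Key constructions}
\begin{lem}\label{le:one}
For every angle table of order $m$, there is a positive definite $G\in\R^{m\times m}$ whose first row-cyclic sweep is regular and has exactly these angles.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial.
Let $G'$, indexed by $2,\dots,m$, realize the angles with $p\ge2$.
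Write $R_q:=R_{1q}(\theta_{1q})$ and $W_q:=R_m\cdots R_{q+1}$, with $W_m:=I$.
For a number $\alpha$ and a vector $v$ to be chosen, set
\[
G_q:=W_q^\top\begin{pmatrix}\alpha&v^\top\\ v&G'\end{pmatrix}W_q\quad(1\le q\le m),
\qquad\text{so that}\qquad G_q=R_qG_{q-1}R_q^\top\quad(q\ge2).
\]
Let $q\ge2$. Then $W_qe_q=e_q$, and the first entry of $W_qe_1$ is $\kappa_q:=\prod_{l>q}\cos\theta_{1l}>0$.
Thus
\[
(G_q)_{1q}=\kappa_qv_q+\sum_{l\ge2}(W_qe_1)_lG'_{lq},
\]
and we choose $v_q$ to make this zero.
The gap $g_q:=(G_q)_{11}-(G_q)_{qq}$ equals $\kappa_q^2\alpha$ plus terms independent of $\alpha$.
Choose $\alpha$ so that every $g_q$ is positive.

The $(1,q)$ pivot block of $G_{q-1}$ now has diagonal gap $g_q\cos2\theta_{1q}>0$ and off-diagonal entry $\frac12g_q\sin2\theta_{1q}$.
So the Jacobi step is regular, has angle $\theta_{1q}$, and produces $G_q$.
Starting from $G_1$, the first row of pivots therefore leaves the trailing block $G'$, which determines the remaining angles.
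Adding a large multiple of $I$ to $G_1$ gives $G$.
\end{proof}

The next lemma is a simple instance of factoring contractions into projections; compare \citet{KW}.

\begin{lem}\label{le:proj}
For every $C\in\R^{m\times m}$, there are $\rho>0$, a matrix $J\in\R^{3m\times m}$ with $J^\top J=I$, and unit vectors $h_1,\dots,h_{6m}\in\R^{3m}$ such that $P_{h_{6m}}\cdots P_{h_1}J=\rho JC$.
\end{lem}

\begin{proof}
For small $\kappa>0$, the matrix
\[
\begin{pmatrix}I&\kappa I&\kappa C\\ \kappa I&I&\kappa I\\ \kappa C^\top&\kappa I&I\end{pmatrix}
\]
is positive definite. Write it as $[J\ J_1\ J_2]^\top[J\ J_1\ J_2]$ with blocks in $\R^{3m\times m}$.
Then
\[
(JJ^\top)(J_2J_2^\top)(J_1J_1^\top)J=\kappa^3JC .
\]
Each factor in parentheses is an orthogonal projection with a kernel of dimension $2m$.
It equals the product of $P_h$ over an orthonormal basis of that kernel.
\end{proof}

\begin{lem}\label{le:shrink}
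Let $T\ge1$ and $\gamma>0$. There are $z_1,z_2,z_3,\nu_0\in\R^3$ with the following properties.
\begin{compactitem}
\item[(a)] The first $T$ row-cyclic sweeps on $z_1,z_2,z_3$ are regular, and all angles are at most $\gamma$ in absolute value. Throughout, $\|z_j\|^2$ stays within $0.1$ of $j$.
\item[(b)] Let $K_t:=P_{z_3}P_{z_2}P_{z_1}$ be formed after $t$ sweeps, and set $\nu_{t+1}:=K_t\nu_t$. Then $0<\|\nu_{t+1}\|\le\gamma\|\nu_t\|$ for $0\le t\le T$.
\end{compactitem}
\end{lem}

\begin{proof}
Take vectors whose Gram matrix $D$ has diagonal $(1,2,3)$, with $d_{12}=d_{13}=\xi$ and $d_{23}=0$.
We let $\xi\downarrow0$ with $T$ fixed.
Part (a) follows by continuity from the regular run at $\xi=0$.
Write $f\asymp g$ if $|f/g|$ stays between two positive constants.

We describe a vector $\nu$ by $u:=(\ip{z_j,\nu})_{j\le3}$, so that $\|\nu\|\asymp\|u\|$.
A Jacobi step multiplies $u$ by its rotation.
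Applying $P_{z_j}$ to $\nu$ replaces $u$ by $u-(u_j/d_{jj})De_j$.
Choose $\nu_0$ with $u=(0,1,0)$.
Then $\nu_1$ has $u=(-\xi/2,0,0)$.

Suppose that, before sweep $t$, we have $d_{23}=0$, the entries $a:=d_{12}$ and $b:=d_{13}$ are nonzero and tend to zero, and $\nu_t$ has $u=(\beta,0,0)$ with $\beta\ne0$.
This holds for $t=1$.
Let $(c_i,s_i)$ be the cosine and sine of the $i$th step.
The three pivot values are $a$, $c_1b$, and $-c_2s_1b$.
Hence $s_1\asymp a$, $s_2\asymp b$, and $s_3\asymp ab$.
After the sweep, $d_{23}=0$, and the new values of $a$, $b$, and $u$ are
\begin{gather*}
a'=-c_3s_1s_2b\asymp ab^2,\qquad b'=s_1s_2s_3b\asymp a^2b^3,\\
u=\beta\,(c_1c_2,\ -c_3s_1-c_1s_2s_3,\ s_1s_3-c_1c_3s_2).
\end{gather*}
In particular, $u_2\asymp a\beta$ and $u_3=\Oc(|b\beta|)$.
The projection $P_{z_1}$ sets $u_1$ to zero and changes $u_2$ and $u_3$ by $\Oc(|a'\beta|)$ and $\Oc(|b'\beta|)$.
Both estimates therefore survive.
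Since $d_{23}=0$, the other two projections give $u=(\beta',0,0)$, where
\[
\beta'=-a'u_2/d_{22}-b'u_3/d_{33}.
\]
The first term is $\asymp a^2b^2\beta$ and the second is $\Oc(a^2b^4|\beta|)$.
Thus $\beta'\asymp a^2b^2\beta$, which is nonzero and $o(|\beta|)$.
This completes the induction and proves (b) for small $\xi$.
\end{proof}

\section{Analysis of the Row-Cyclic Case}

\subsection{Proof of Theorem~\ref{th:upper}: The upper bound}\label{ap:upper}
We bound the off-diagonal mass at the start of a sweep by the pivot values seen during it.
The device is to solve each rotation for one input and one output, as in passing from a scattering matrix to a transfer matrix.

Arrange one sweep from $A$ in waves, by Lemma~\ref{le:order}(a).
Let $A_r$ be the matrix before wave $r$, and let $A_{2n}$ be the final matrix.
Let $\omega$ be the largest absolute pivot value in the sweep.
For $p<q$, define
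\[
b(p,q):=\Big(\sum_{i=p}^{q-1}(A_{p+q})_{iq}^2\Big)^{1/2},\qquad
f(p,q):=\Big(\sum_{i=p+1}^{q}(A_{p+q+1})_{ip}^2\Big)^{1/2},
\]
and put $b(p,p)=f(p,p)=0$.

Fix $p<q$ and let $\mathcal I:=\{p+1,\dots,q-1\}$.
Wave $p+q$ pairs indices of $\mathcal I$ only with each other, so it acts on them by an orthogonal matrix $Q$.
Let $x,y$ be columns $p,q$ restricted to $\mathcal I$ before this wave, and let $x',y'$ be the same columns after it.
With $c,s$ belonging to the step at $(p,q)$, we have $x'=Q(cx+sy)$ and $y'=Q(-sx+cy)$.
Therefore
\[
y=(Q^\top y'+sx)/c,\qquad x'=(Qx+sy')/c .
\]
By definition, $\|x\|=f(p,q-1)$, $\|y'\|=b(p+1,q)$, and $b(p,q)\le\omega+\|y\|$.
Also $f(p,q)=\|x'\|$, since the pivot has just been annihilated.
As $1/c\le\sqrt2$ and $|s|/c\le1$, we obtain
\[
b(p,q)\le\omega+\sqrt2\,b(p+1,q)+f(p,q-1),\qquad
f(p,q)\le b(p+1,q)+\sqrt2\,f(p,q-1).
\]
Let $\mu_d$ be the largest value of $b$ or $f$ with $q-p=d$.
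Then $\mu_0=0$ and $\mu_d\le\omega+(1+\sqrt2)\mu_{d-1}$.
It follows that $\mu_d\le\omega\,((1+\sqrt2)^d-1)/\sqrt2\le6^{d/2}\omega$.

All waves before wave $q+1$ involve only indices below $q$.
They preserve the norm of $(a_{1q},\dots,a_{q-1,q})$, so
\[
S(A)^2=\sum_{q=2}^nb(1,q)^2\le\omega^2\sum_{q=2}^n6^{q-1}\le6^n\omega^2 .
\]
The sweep lowers $S^2$ by at least $\omega^2$, which proves the theorem.\qed

\subsection{Proof of Theorem~\ref{th:repeat}: Repeating a sweep}\label{ap:repeat}
\emph{Step 1: The vectors.}
Take $G$ from Lemma~\ref{le:one} and write $G=Z^\top Z$ with $Z$ invertible.
Let $U$ be the product of the table's rotations, so that the sweep maps $G$ to $UGU^\top$.
Lemma~\ref{le:proj} with $C:=ZUZ^{-1}$ gives $\rho$, $J$, and $h_i$ with
\begin{equation}\label{eq:reset}
P_{h_{6m}}\cdots P_{h_1}\,JZU^\top=\rho\,JZ .
\end{equation}
We shall choose three positive parameters $\Lambda$, $\gamma$, and $\delta$, in this order.
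Take $z_j$, $K_t$, and $\nu_t$ from Lemma~\ref{le:shrink} for $T$ and $\gamma$.
In the space $(\R^{6m}\otimes\R^3)\oplus(\R^{3m}\otimes\R^3)$, list the following four groups in the order shown, with $(i,j)$ ordered lexicographically:
\[
\begin{array}{c|c|l|l}
\text{group}&\text{level}&\text{vectors}&\text{range}\\ \hline
\gM&1&(\Lambda i\,e_i\otimes\nu_0)\oplus(h_i\otimes\nu_0)&1\le i\le6m\\
\gE&0&(2^i e_i\otimes z_j)\oplus0&1\le i\le6m,\ 1\le j\le3\\
\gX&2&0\oplus(JZU^\top e_i\otimes\nu_0)&1\le i\le m\\
\gF&0&0\oplus(2^{6m+i}e_i\otimes z_j)&1\le i\le3m,\ 1\le j\le3
\end{array}
\]
There are $6m+18m+m+9m=34m$ vectors, and $\gX$ occupies the stated positions.
Multiply each vector of level $\ell$ by $\delta^\ell$, and let $H$ be the resulting Gram matrix.
By Lemma~\ref{le:order}(b), we may run each sweep in the phases
\[
\gM\gM,\ \gM\gE,\ \gM\gX,\ \gM\gF,\ \gE\gE,\ \gE\gX,\ \gE\gF,\ \gX\gX,\ \gX\gF,\ \gF\gF .
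\]

\emph{Step 2: The reduced process.}
Consider the reduced steps of Lemma~\ref{le:freeze}.
The vectors of level $0$ are unaffected by the others.
They form mutually orthogonal triples, each a scaled copy of the triple in Lemma~\ref{le:shrink}.
Vectors from different triples have different lengths, because $3.1<4\cdot0.9$.
Hence all steps within level $0$ are regular, with angles at most $\gamma$ in absolute value.

Call a vector $(x\otimes\nu_r)\oplus(y\otimes\nu_{r'})$ a vector of \emph{type} $(r,r')$ with \emph{coefficients} $(x,y)$.
We claim that, at the start of sweep $t$, the vectors of $\gM$ have type $(t-1,t-1)$ and those of $\gX$ have type $(t,t-1)$.
This holds for $t=1$, since $x=0$ on $\gX$.
During sweep $t$ the following happens.
\begin{compactitem}
\item Phase $\gM\gM$ combines vectors of type $(t-1,t-1)$.
\item Phase $\gM\gE$ applies $I\otimes K_{t-1}$ to the first summand, so $\gM$ gets type $(t,t-1)$.
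\item Phase $\gM\gX$ projects vectors of type $(t,t-1)$ against vectors of the same type.
\item Phase $\gM\gF$ applies $I\otimes K_{t-1}$ to the second summand, so $\gM$ gets type $(t,t)$.
\item Phase $\gE\gX$ follows $\gE\gE$. It applies $I\otimes K_t$ to the first summand, so $\gX$ gets type $(t+1,t-1)$.
\item Phase $\gX\gX$ combines vectors of type $(t+1,t-1)$.
\item Phase $\gX\gF$ precedes $\gF\gF$. It applies $I\otimes K_{t-1}$ to the second summand, so $\gX$ gets type $(t+1,t)$.
\end{compactitem}
This proves the claim.
The coefficients change only in phases $\gM\gM$, $\gM\gX$, and $\gX\gX$.
In these phases, the inner product is $\|\nu_{t-1}\|^2$ times $w\ip{x,x'}+\ip{y,y'}$, where respectively
\begin{equation}\label{eq:weights}
w=1,\qquad w=\frac{\|\nu_t\|^2}{\|\nu_{t-1}\|^2}\le\gamma^2,\qquad
w=\frac{\|\nu_{t+1}\|^2}{\|\nu_{t-1}\|^2}\le\gamma^4 .
\end{equation}
The common positive factor affects neither angles nor projections.
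So the evolution of the coefficients depends on $\gamma$ only through the weights \eqref{eq:weights}.

\emph{Step 3: The limiting weights.}
Replace these weights by $1,0,0$.
The coefficients of $\gM$ undergo $T$ ordinary sweeps.
Their Gram matrix, divided by $\Lambda^2$, tends to $\mathrm{diag}(1^2,\dots,(6m)^2)$ as $\Lambda\to\infty$.
These sweeps are therefore regular for large $\Lambda$, and their angles tend to zero.
In particular, the $y$-part of the $i$th vector of $\gM$ tends to $h_i$ at every step.

With $w=0$, the projection factors and angles in phases $\gM\gX$ and $\gX\gX$ depend only on the $y$-parts.
Collect the $y$-parts of $\gX$ as the columns of a matrix $Y$, initially $JZU^\top$.
Suppose first that the $y$-parts of $\gM$ are exactly the $h_i$, and that $Y=\rho^{t-1}JZU^\top$ before sweep $t$.
By \eqref{eq:reset}, phase $\gM\gX$ gives $Y=\rho^tJZ$, whose Gram matrix is $\rho^{2t}G$.
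Phase $\gX\gX$ is then regular, has exactly the angles of the table, and gives $Y=\rho^tJZU^\top$.
By induction, this happens in every sweep.

By continuity, we can now fix a finite $\Lambda$ for which the first $T$ sweeps with weights $1,0,0$ satisfy three conditions:
\begin{compactitem}
\item all steps in $\gM\gM$ and $\gX\gX$ are regular;
\item their angles are within $\varepsilon/3$ of zero and of the table, respectively;
\item all $y$-parts in $\gM$ are nonzero.
\end{compactitem}

\emph{Step 4: The choice of $\gamma$ and $\delta$.}
A projection in phase $\gM\gX$ has the form
\[
(x,y)\ \mapsto\ (x,y)-\frac{w\ip{x,x'}+\ip{y,y'}}{w\|x'\|^2+\|y'\|^2}\,(x',y').
\]
It is continuous in all its arguments near $w=0$, because $y'\ne0$.
Regular steps are continuous as well.
So we can fix $\gamma<\varepsilon/2$ such that the three conditions hold for the true weights \eqref{eq:weights}, with $2\varepsilon/3$ in place of $\varepsilon/3$.
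The reduced process then satisfies the hypotheses of Lemma~\ref{le:freeze}.
A sufficiently small $\delta$ completes the proof.\qed

\subsection{Proof of Theorem~\ref{th:lower}: The lower bound}\label{ap:lower}
\emph{Step 1: The angle table.}
Let $m:=3k$, $\vartheta:=\arccos(3/4)<\pi/4$, and $\eta:=(3/4)^k$.
Define a unit vector $\psi\in\R^k$ by
\[
\psi_l:=\frac{(3/4)^{l-1}\sin\vartheta}{\sqrt{1-\eta^2}} .
\]
Split $\{1,\dots,m\}$ into consecutive zones $\mathcal Z_1,\mathcal Z_2,\mathcal Z_3$ of size $k$.
Let $p_i$ be the first index of $\mathcal Z_i$.
Let $e^{(i)}:=e_{p_i}$, and let $\psi^{(i)}\in\R^m$ be $\psi$ placed on $\mathcal Z_i$.
The nonzero angles of the table are
\begin{gather*}
\theta_{p_i,\,p_i+l-1}:=\arctan\frac{\psi_l}{(\psi_1^2+\dots+\psi_{l-1}^2)^{1/2}}\qquad(1\le i\le3,\ 2\le l\le k),\\
\theta_{p_1q}:=-\vartheta\ \ (q\in\mathcal Z_2),\qquad
\theta_{p_2q}:=-\vartheta\ \ (q\in\mathcal Z_3),\qquad
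\theta_{qp_3}:=\vartheta\ \ (q\in\mathcal Z_1).
\end{gather*}
They lie in $(-\pi/4,\pi/4)$, since $\psi$ is positive and strictly decreasing.

The rotations inside $\mathcal Z_i$ map $\psi^{(i)}$ to $e^{(i)}$, one coordinate at a time.
Now let $(i,j)$ be one of $(1,2)$, $(2,3)$, and $(3,1)$, and apply the rotations between $\mathcal Z_i$ and $\mathcal Z_j$ to $e^{(i)}$.
Each of the $k$ nontrivial rotations places $\sin\vartheta$ times the current coordinate $p_i$ on the next index of $\mathcal Z_j$, and multiplies coordinate $p_i$ by $3/4$.
Their product therefore acts by
\begin{equation}\label{eq:hop}
e^{(i)}\ \mapsto\ \eta\,e^{(i)}+\sqrt{1-\eta^2}\,\psi^{(j)} .
\end{equation}
The squared distance of this vector from $\psi^{(j)}$ is $2-2\sqrt{1-\eta^2}\le2\eta^2$.

\emph{Step 2: Two interleaved copies.}
Take $H$ from Theorem~\ref{th:repeat} for this table, for $T$, and for an accuracy $\varepsilon$ chosen below.
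Let $B_0\in\R^{34m\times34m}$ equal $\psi^{(1)}(e^{(3)})^\top$ on $\gX\times\gX$ and zero elsewhere, so that $\|B_0\|_F=1$.
For $\zeta>0$, define a symmetric matrix $A$ of order $68m=204k$ by its blocks on the odd and even indices:
\[
A_{\rm odd,odd}:=I+\zeta^3H,\qquad A_{\rm even,even}:=2I+\zeta^3H,\qquad A_{\rm odd,even}:=\zeta^2B_0 .
\]
The row-cyclic ordering restricts to the row-cyclic ordering on each parity class.
We claim that, as $\zeta\downarrow0$, the first $T$ sweeps are regular and the blocks after each step are
\begin{equation}\label{eq:blocks}
I+\zeta^3(H'+o(1)),\qquad 2I+\zeta^3(H''+o(1)),\qquad \zeta^2(B+o(1)).
\end{equation}
Here $H'$ and $H''$ follow the run of $H$, and $B$ evolves from $B_0$ by three linear rules:
\begin{compactitem}
\item an odd--odd step replaces $B$ by $RB$, where $R$ is the corresponding rotation in the run of $H$;
\item an even--even step replaces $B$ by $BR^\top$, with $R$ defined likewise;
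\item a step at the indices $2p-1$ and $2q$ sets $B_{pq}$ to zero.
\end{compactitem}
For equal parities, the induction step follows from the regularity of the run of $H$ and from shift and scale invariance.
For unequal parities, the diagonal gap has absolute value $1+o(1)$, so the step is regular with angle $\Oc(\zeta^2)$.
It annihilates the pivot, changes the two diagonal blocks by $\Oc(\zeta^4)$, and changes the other entries of the mixed block by $\Oc(\zeta^5)$.
This proves \eqref{eq:blocks}.
Writing $B_T$ for $B$ after $T$ sweeps, we conclude that
\begin{equation}\label{eq:ratio}
\lim_{\zeta\downarrow0}\ S(\tilde A_T)/S(A)=\|B_T\|_F .
\end{equation}

\emph{Step 3: The mixed block survives.}
The matrix $B_T$ depends continuously on the finitely many angles in the run of $H$, and on nothing else about $H$.
As $\varepsilon\downarrow0$, it tends to the matrix $B_T^*$ obtained from the exact table on $\gX$ and zero angles elsewhere.
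In that process, $B$ stays supported on $\gX\times\gX$.
So only steps among the $2m$ consecutive indices $\{2p-1,2p:p\in\gX\}$ matter.

The linear rules commute for disjoint pairs of indices.
By Lemma~\ref{le:order}(b), we may thus group these steps into the six phases $(i,j)$ given by the three doubled zones.
Each phase is a linear map that does not increase the Frobenius norm.

Suppose that $B=ab^\top$ or $B=ba^\top$, where $b$ vanishes on $\mathcal Z_i\cup\mathcal Z_j$.
The rotations of phase $(i,j)$ fix $b$, and every entry that the phase sets to zero is already zero.
The phase therefore only applies its rotations to $a$.
Consider the following sequence of factor pairs:
\[
\begin{array}{c|ccccccc}
\text{after phase}&\text{start}&(1,1)&(1,2)&(1,3)&(2,2)&(2,3)&(3,3)\\ \hline
\text{one factor}&\psi^{(1)}&e^{(1)}&\psi^{(2)}&\psi^{(2)}&e^{(2)}&\psi^{(3)}&e^{(3)}\\
\text{other factor}&e^{(3)}&e^{(3)}&e^{(3)}&\psi^{(1)}&\psi^{(1)}&\psi^{(1)}&\psi^{(1)}
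\end{array}
\]
In every phase, the unchanged factor vanishes on the zones involved.
By Step~1, each phase $(i,i)$ maps the rank-one matrix of the preceding column exactly to that of its own column.
By \eqref{eq:hop}, each of the other three phases does so with error at most $\sqrt2\,\eta$.
The last column is the first with the factors exchanged, so the argument applies to every sweep.

Later phases do not enlarge earlier errors.
Hence $B_T^*$ is within $3\sqrt2\,T\eta$ of a matrix of Frobenius norm one, and
\[
\|B_T^*\|_F\ge1-3\sqrt2\,T\eta>1-5T\eta .
\]
Choose $\varepsilon$ so that $\|B_T\|_F>1-5T\eta$.
By \eqref{eq:ratio}, the claimed inequality holds for small $\zeta$.
For such $\zeta$, the eigenvalues of $A$ and all diagonal entries in the run lie within $1/4$ of $1$ or $2$.
If $n>204k$, append a diagonal block with distinct entries in $[4/3,5/3]$.
Every additional step is regular and has angle zero.\qed

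\section{Analysis of the Reshuffled Case}\label{ap:rr}
\begin{proof}[The proof of Theorem~\ref{th:rr}]
It suffices to treat one sweep from a fixed matrix with $S^2=1$.
Let $\Gamma_k$ be the graph on $\{1,\dots,n\}$ formed by the first $k$ pivot pairs, and let $d_k$ be its maximum degree.
Write $\E_k$ for the expectation conditioned on the first $k$ steps.
After these steps, let $V_k$ and $W_k$ be the sums of $a_{pq}^2$ over the visited and unvisited pairs.
Let $D_k:=1-V_k-W_k$ be the progress so far.
The next pivot is uniform among the unvisited pairs, so
\begin{equation}\label{eq:progress}
\E_k[D_{k+1}-D_k]=W_k/(N-k).
\end{equation}

The quantity $V_k$ is the mass that has drifted into visited positions, and we bound its growth by the progress.
A step at $\{p,q\}$ adds a zero entry to the visited set and preserves $a_{pr}^2+a_{qr}^2$ for every other $r$.
The visited part of this sum can grow only if exactly one of $\{p,r\}$ and $\{q,r\}$ is visited.
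It then grows by at most the square of the unvisited entry.

Sum these bounds over all possible next pivots.
An unvisited entry $\{p,r\}$ is counted at most once for each edge of $\Gamma_k$ at $p$ or at $r$, hence at most $2d_k$ times.
Therefore
\begin{equation}\label{eq:drift}
\E_k[V_{k+1}-V_k]\le\frac{2d_kW_k}{N-k}=2d_k\,\E_k[D_{k+1}-D_k].
\end{equation}

Let $K:=\lfloor n^{3/2}/24\rfloor$. Since $N\ge n^2/4$, we have $N-K\ge5n^2/24$.
Any $j$ given edges all lie in $\Gamma_K$ with probability at most $(K/N)^j$.
The degree $X$ of a fixed vertex in $\Gamma_K$ thus satisfies
\[
\E[2^X]=\sum_j\E\binom Xj\le(1+K/N)^{n-1}\le e^{2K/n}.
\]
Summing over the vertices, and using Jensen's inequality and $\log_2n\le1.07\sqrt n$, gives
\[
\E[d_K]\le\log_2n+3K/n\le1.2\sqrt n .
\]
Since $V_0=0$ and $W_k\le1$, summing \eqref{eq:drift} yields
\[
\E[V_k]\le\frac{2K\,\E[d_K]}{N-K}\le0.48<\frac12\qquad(0\le k\le K).
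\]
Put $D:=\E[D_N]$. As $D_k$ is nondecreasing, $\E[W_k]\ge\frac12-D$ for $k\le K$.
Summing \eqref{eq:progress} over $0\le k\le K$ gives $D\ge\beta(\frac12-D)$, where $\beta:=(K+1)/N\ge1/(12\sqrt n)$.
Consequently,
\[
D\ge\frac{\beta}{2(1+\beta)}\ge\frac1{24\sqrt n+2}\ge\frac1{26\sqrt n}.
\]
Applying this conditionally to each sweep proves the theorem.
\end{proof}

\end{document}
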